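# The range of reduced filtered K-theory and the classification of all purely infinite graph C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arklint, Bentmann and Katsura determined the range of reduced filtered K-theory on purely infinite graph C\*-algebras with finitely many ideals. We determine the range with no restriction on the ideal lattice, and show that their description remains valid exactly under a descending chain condition. We prove that this invariant strongly classifies all purely infinite graph C\*-algebras up to stable isomorphism. We also characterize these algebras intrinsically and solve their extension problem up to stable isomorphism.

## 1. Introduction

Graphs are countable, ideals are closed and two-sided, and sums of ideals are closed sums. Pure infiniteness is in the sense of [KR1].

### 1.1 Previous results

*Range.* Over a finite primitive ideal space, the reduced filtered K-theories of purely infinite graph algebras are the countable exact modules with free $K_1$-groups [ABK]. For arbitrary ideal lattices, Ara, Bosa, Cantier, Pardo and Vilalta [ABCPV] recently realized every countable, primely generated, regular, conical refinement monoid by a purely infinite graph algebra. That theorem prescribes the Murray–von Neumann monoid, but not the $K_1$-groups or the index maps.

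*Classification.* Reduced filtered K-theory classifies purely infinite Cuntz–Krieger algebras [R] and, with order added, all unital graph algebras [ERRS]. For non-unital purely infinite graph algebras it was known to be complete in special cases, for example with at most four primitive ideals [ARR]. Bentmann and Meyer [BM] classified purely infinite graph algebras with finitely many ideals by a different invariant, which involves an $\operatorname{Ext}^2$ obstruction class. Results for infinitely many ideals concern special primitive ideal spaces, such as $T_1$ spaces [G0].

*Characterization.* Bentmann [B] characterized purely infinite Cuntz–Krieger algebras and solved their extension problem. He left the case of purely infinite graph algebras open.

### 1.2 The invariant

For an element $x$ of a countable poset $P$, write
$${\downarrow}x=\{y\le x\},\qquad \partial x=\{y<x\},\qquad {\uparrow}x=\{y\ge x\},\qquad W_x=P\setminus{\uparrow}x .$$
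The letters $U,V$ denote down-sets of $P$. We call $P$ *well-founded* if it has no infinite strictly decreasing sequence.

A C\*-algebra $A$ is *tight over $P$* if it is equipped with a lattice isomorphism $U\mapsto A(U)$ from down-sets to ideals. For $U\subseteq V$ put $A(V\setminus U)=A(V)/A(U)$.

Call an ideal *local* if it is not the sum of the ideals properly contained in it. Let $P_A$ be the poset of local ideals of $A$, and consider the property

**(L)** every ideal of $A$ is a sum of local ideals.

By distributivity, a local ideal contained in a sum of ideals is contained in one of them. So (L) implies that $A$ is tight over $P_A$. Conversely, a tight algebra satisfies (L), and its local ideals are the $A({\downarrow}x)$. If $A$ is separable then $P_A$ is countable, because $\operatorname{Prim}A$ is second countable. We shall see that every purely infinite graph algebra satisfies (L).

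A **web** $M$ over $P$ consists of

* a functor $M_0$ from $P$ to countable abelian groups, extended to down-sets by $M_0(U)=\operatorname{colim}_{x\in U}M_0(x)$;
* countable abelian groups $M_1(x)$ and homomorphisms $\delta_x\colon M_1(x)\to M_0(\partial x)$, for $x\in P$.

A morphism $\psi=(\psi_0,\psi_1)$ is a family of homomorphisms commuting with all structure maps. The web is **admissible** if every $M_1(x)$ is free and every sequence $M_1(x)\to M_0(\partial x)\to M_0(x)$ is exact. Put $\overline M_0(x)=\operatorname{coker}(M_0(\partial x)\to M_0(x))$.

Let $A$ be separable, of real rank zero, and tight over $P$. For a finite cover of $U$ by down-sets $U_i\subseteq U$, the sequence
$$\bigoplus_{i,j}K_0(A(U_i\cap U_j))\to\bigoplus_iK_0(A(U_i))\to K_0(A(U))\to0$$
is exact [ABK, §3]. By continuity of $K_0$ this holds for every cover. Covering $U$ and the sets ${\downarrow}x\cap{\downarrow}y$ by principal down-sets gives
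$$K_0(A(U))=\operatorname{colim}_{x\in U}K_0(A({\downarrow}x)).\tag{1.1}$$
So the groups $M_0(x)=K_0(A({\downarrow}x))$ and $M_1(x)=K_1(A(\{x\}))$, with the index maps, form a web $\mathrm{FK}(A)$.

For finite $P$ this is the reduced filtered K-theory of [ABK], with the order reversed. Admissible webs are then their countable exact $\mathcal R$-modules with free $K_1$-groups.

A web $M$ is **finite** if it is admissible, $M_0$ is a finitely presented functor, and $\bigoplus_xM_1(x)$ is finitely generated. A morphism $L\to M$ is **pure** if for all $x$ and all primes $p$ the maps
$$L_1(x)/p\to M_1(x)/p\qquad\text{and}\qquad \overline L_0(x)[p]\to\overline M_0(x)[p]$$
are injective. Here $G/p=G/pG$ and $G[p]=\{g:pg=0\}$.

### 1.3 New results

**Theorem A (range).** *For a web $M$ over a countable poset $P$, the following are equivalent.*

(a) *$M\cong\mathrm{FK}(C^*(E))$ for a purely infinite graph algebra $C^*(E)$ that is tight over $P$.*

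(b) *$M$ is the inductive limit of a sequence of finite webs with pure connecting morphisms.*

(c) *$M$ is admissible, and every morphism from a finite web to $M$ factors through a pure morphism from a finite web to $M$.*

*In (a), all vertices of $E$ can be taken to be regular and to support two loops. Moreover:*

(i) *The range consists of all admissible webs if and only if $P$ is well-founded.*

(ii) *For every $P$, an admissible web lies in the range after adding to each $M_1(x)$ a summand $\mathbb Z^{(\mathbb N)}$ on which $\delta_x$ vanishes. In particular, every functor $M_0$ occurs.*

The range theorem for graph algebras in [ABK, §4] is the case of finite $P$.

**Theorem B (classification).** *Let $A$ and $B$ be purely infinite graph C\*-algebras. Every isomorphism $(P_A,\mathrm{FK}(A))\to(P_B,\mathrm{FK}(B))$ is induced by an isomorphism $A\otimes\mathbb K\to B\otimes\mathbb K$.*

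Eilers, Restorff and Ruiz conjectured that ordered filtered K-theory classifies graph algebras with finitely many ideals [ERR]. Theorem B contains the purely infinite case of this conjecture. To my knowledge, that case is new as well.

Write $K_*(A;\mathbb Z/p)=K_*(A\otimes\mathcal O_{p+1})$.

**Theorem C (characterization).** *A C\*-algebra $A$ is stably isomorphic to a purely infinite graph algebra if and only if the following hold.*

(C1) *$A$ is separable, nuclear, purely infinite and of real rank zero, and its ideals satisfy the UCT.*

(C2) *$A$ satisfies (L).*

(C3) *$K_1(A/I)$ is free for every ideal $I$.*

(C4) *For every prime $p$ and every family $(I_\alpha)$ of ideals, the map*
$$K_1\Big(A\big/\bigcap_\alpha I_\alpha;\mathbb Z/p\Big)\to\prod_\alpha K_1(A/I_\alpha;\mathbb Z/p)$$
*is injective.*

*If $P_A$ is well-founded, (C3) and (C4) can be replaced by the condition that all simple subquotients have free $K_1$.*

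Condition (C4) does not follow from the others (Example 7.2).

**Corollary D (extensions).** *Let $0\to I\to A\to B\to0$ be exact, with $I$ and $B$ stably isomorphic to purely infinite graph algebras. Then $A$ is stably isomorphic to a graph algebra if and only if $A$ satisfies (L) and the exponential map $K_0(B)\to K_1(I)$ vanishes.*

Sections 2 and 3 are algebraic and study webs through two-term complexes. Section 4 turns complexes into graphs. Sections 5 and 6 attach complexes to C\*-algebras, and Section 7 combines the results.

## 2. Two-term complexes

A *filtered group* is a countable abelian group $N$ with subgroups $N(U)$ such that $N(P)=N$ and $N(U)=\sum_{x\in U}N({\downarrow}x)$. A homomorphism is *filtered* if it maps each $N(U)$ into $N'(U)$.

A filtered group $Q$ is *free* if $Q=\bigoplus_xQ_x$ with each $Q_x$ free abelian and $Q(U)=\bigoplus_{x\in U}Q_x$. We then put $Q(Y)=\bigoplus_{x\in Y}Q_x$ for any $Y\subseteq P$. Bases are always unions of bases of the $Q_x$, and a basis element in $Q_x$ has *label* $x$.

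A filtered map $f$ of free filtered groups has diagonal blocks $f_x\colon Q_x\to Q'_x$, and $(fg)_x=f_xg_x$. For groups of finite rank, block triangularity gives:

**(T)** An endomorphism with nilpotent diagonal blocks is nilpotent. A map with invertible diagonal blocks has a filtered inverse.

A **complex** is a filtered map $D\colon Q^1\to Q^0$ of free filtered groups. It is *finite* if both have finite rank. Its web $M=\mathrm{FK}(D)$ is given by
$$M_0(U)=Q^0(U)/DQ^1(U),\qquad M_1(x)=\ker D_x,\qquad \delta_x(t)=[Dt].$$
The first formula agrees with the colimit definition because $Q(U)=\operatorname{colim}_{x\in U}Q({\downarrow}x)$ for free $Q$, and colimits commute with cokernels. By the snake lemma, $M$ is admissible and $\overline M_0(x)=\operatorname{coker}D_x$.

Filtered chain maps induce morphisms of webs. A *stabilization* $D\oplus\mathrm{id}_R$, with $R$ free, has the same web as $D$.

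Since $\operatorname{im}D_x$ is free, we can write $Q^1_x=\ker D_x\oplus B_x$. A basis of $Q^1$ is *adapted* if it is a union of bases of these summands.

**Lemma 2.1.** *Let $\psi\colon\mathrm{FK}(D)\to\mathrm{FK}(D')$ be a morphism. There is a filtered map $f^0\colon Q^0\to Q'^0$ inducing $\psi_0$. For every such $f^0$ there is a filtered $f^1\colon Q^1\to Q'^1$ with $D'f^1=f^0D$ and $f^1_x=\psi_1$ on $\ker D_x$ for all $x$.*

*Proof.* Define $f^0$ by lifting on a basis. Let $b$ be an element of an adapted basis of $Q^1$, with label $x$.

If $b\in B_x$, then $f^0Db$ has class zero in $\mathrm{FK}(D')_0(x)$. So $f^0Db=D't$ for some $t\in Q'^1({\downarrow}x)$. Put $f^1b=t$.

If $b\in\ker D_x$, then $f^0Db-D'\psi_1b$ lies in $Q'^0(\partial x)$. Its class in $\mathrm{FK}(D')_0(\partial x)$ is $\psi_0\delta_xb-\delta'_x\psi_1b=0$. So it equals $D't$ for some $t\in Q'^1(\partial x)$. Put $f^1b=\psi_1b+t$. ∎

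For finite matrices, the next statement is a stable form of a theorem of Boyle and Huang [BH]. Infinite unitriangular matrices need not be invertible, so we use an intertwining argument in the style of Elliott.

**Proposition 2.2.** *Every isomorphism $\psi\colon\mathrm{FK}(D)\to\mathrm{FK}(D')$ is induced by a filtered chain isomorphism between stabilizations of $D$ and $D'$.*

*Proof.* Let $a\colon Q^0\to Q'^0$ induce $\psi_0$, and let $a'\colon Q'^0\to Q^0$ induce $\psi_0^{-1}$. Replace $D$ by $D\oplus\mathrm{id}_{Q'^0}$ and $D'$ by $\mathrm{id}_{Q^0}\oplus D'$. Then
$$f^0(q,q')=\big(q-a'q',\ q'+a(q-a'q')\big)$$
is a filtered automorphism of $Q^0\oplus Q'^0$ inducing $\psi_0$. We keep the original notation for the stabilized complexes.

Let $H$ be the set of maps $f^1$ as in Lemma 2.1 for $(\psi,f^0)$. Let $H'$ be the corresponding set for $(\psi^{-1},(f^0)^{-1})$. Both are nonempty.

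*Claim. For $f\in H$ and a finite set $S\subseteq Q^1$, there is $g\in H'$ with $gf=\mathrm{id}$ on $S$.*

Take any $g_0\in H'$ and put $n=g_0f-1$. Then $Dn=0$, so $n_x$ maps into $\ker D_x$. Also $n_x$ vanishes on $\ker D_x$.

Let $\pi$ be the coordinate projection onto the span of finitely many elements of an adapted basis, chosen so that $S\subseteq\operatorname{im}\pi$. Since $\pi_x$ preserves $\ker D_x$, we have $n_x\pi_xn_x=0$. By (T), $\pi n\pi$ is nilpotent, and hence so is $n\pi$.

Thus $u=1+n\pi$ is a filtered automorphism. It satisfies $Du=D$ and $u_x=\mathrm{id}$ on $\ker D_x$, and it agrees with $g_0f$ on $S$. So $g=u^{-1}g_0$ lies in $H'$ and proves the claim.

Apply the claim and its mirror image alternately. We obtain $f_k\in H$, $g_k\in H'$, and increasing finite sets $S_k$, $S'_k$ exhausting $Q^1$, $Q'^1$, such that
$$g_kf_k=\mathrm{id}\text{ on }S_k,\qquad f_kS_k\subseteq S'_k,\qquad f_{k+1}g_k=\mathrm{id}\text{ on }S'_k,\qquad g_kS'_k\subseteq S_{k+1}.$$
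Then $f_{k+1}=f_k$ on $S_k$ and $g_{k+1}=g_k$ on $S'_k$. The pointwise limits lie in $H$ and $H'$ and are mutually inverse. ∎

## 3. Which webs come from complexes

**Lemma 3.1.** *Let $M$ be admissible.*

1. *If $P$ is well-founded, then $M\cong\mathrm{FK}(D)$ for a complex $D$.*
2. *If $M$ is finite, then $M\cong\mathrm{FK}(D)$ for a finite complex $D$.*
3. *For any $P$, the enlarged web in Theorem A(ii) is isomorphic to $\mathrm{FK}(D)$ for a complex $D$. In particular $M$ is a retract of some $\mathrm{FK}(D)$.*

*Proof.* Choose a free $Q^0$ and a natural surjection $Q^0({\downarrow}x)\to M_0(x)$, with kernel $\Omega(x)$. Put $\Omega^-(x)=\sum_{y<x}\Omega(y)$. By right exactness of colimits, $M_0(\partial x)=Q^0(\partial x)/\Omega^-(x)$.

Let $B_x$ be the image of $\Omega(x)$ under the projection to $Q^0_x$. It is free, so there is a section $s_x\colon B_x\to\Omega(x)$. Since $M_1(x)$ is free, $\delta_x$ lifts to $d_x\colon M_1(x)\to Q^0(\partial x)$. Exactness of $M$ says that
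$$\Omega(x)\cap Q^0(\partial x)=\operatorname{im}d_x+\Omega^-(x).$$
Put $Q^1_x=M_1(x)\oplus B_x$, and let $D$ be $(d_x,s_x)$ on $Q^1_x$. Then $\ker D_x=M_1(x)$ and
$$\Omega(x)=DQ^1_x+\Omega^-(x).\tag{3.1}$$
So $\mathrm{FK}(D)\cong M$ provided that $DQ^1({\downarrow}x)=\Omega(x)$ for all $x$.

Suppose that $S\subseteq P$ is well-founded and that $\Omega(x)=\sum_{y\in S,\,y\le x}\Omega(y)$ for all $x$. Induction on $S$ using (3.1) gives the required equality for $x\in S$, and hence for all $x$.

For (1), take $S=P$. For (2), take $Q^0$ from a finite presentation of $M_0$, and let $S$ be the finite set of labels of the relations. Then $Q^1$ has finite rank.

For (3), add to $Q^1_x$ a summand $\mathbb Z^{(\mathbb N)}$ and map it onto $\Omega^-(x)$. Now $DQ_x^1=\Omega(x)$. The new summand lies in $\ker D_x$, and $\delta_x$ vanishes on it. ∎

**Proposition 3.2.** *Conditions (b) and (c) of Theorem A are each equivalent to*

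(d) *$M\cong\mathrm{FK}(D)$ for a complex $D$.*

*Proof.* For $M=\mathrm{FK}(D)$ we use the universal coefficient sequence, which is natural for chain maps:
$$0\to M_1(x)/p\to\ker(D_x\bmod p)\to\overline M_0(x)[p]\to0.\tag{3.2}$$

(d)⇒(c). Fix an adapted basis of $Q^1$ and a basis of $Q^0$. Exhaust $D$ by increasing finite subcomplexes $D^{(n)}$ spanned by basis elements. Then $\mathrm{FK}(D)=\varinjlim\mathrm{FK}(D^{(n)})$.

The groups $\ker D_x^{(n)}$ and $B_x^{(n)}$ are direct summands of $\ker D_x$ and $B_x$. By (3.2), $\overline M_0(x)[p]\cong\ker(B_x/p\to Q^0_x/p)$, and likewise for $D^{(n)}$. Hence $\mathrm{FK}(D^{(n)})\to\mathrm{FK}(D)$ is pure.

By Lemmas 3.1(2) and 2.1, a morphism from a finite web to $\mathrm{FK}(D)$ is induced by a chain map from a finite complex. It therefore factors through some $\mathrm{FK}(D^{(n)})$.

(c)⇒(b). By Lemma 3.1(3) there are morphisms $\iota\colon M\to\mathrm{FK}(D)$ and $\rho\colon\mathrm{FK}(D)\to M$ with $\rho\iota=\mathrm{id}$. Exhaust $D$ as above.

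Suppose we are given a pure morphism $\sigma\colon L\to M$ with $L$ finite, a finite set $S$ of elements of the groups $M_i(x)$, and a finite set $S'$ of elements of the groups $L_i(x)$ killed by $\sigma$. As above, $\iota\sigma$ factors through some $\mathrm{FK}(D^{(n)})$. For large $n$, the map $L\to\mathrm{FK}(D^{(n)})$ kills $S'$, and the image of $\mathrm{FK}(D^{(n)})$ in $\mathrm{FK}(D)$ contains $\iota S$.

Apply (c) to the composite $\mathrm{FK}(D^{(n)})\to\mathrm{FK}(D)\to M$. We obtain a finite web $L'$, a pure $\sigma'\colon L'\to M$ whose image contains $S$, and $\tau\colon L\to L'$ killing $S'$, with $\sigma'\tau=\sigma$. Since $\sigma$ is pure, so is $\tau$.

Iterate this step, starting from $L=0$. All groups are countable, so we can arrange that every element of $M$ is eventually hit and every kernel element at every stage is eventually killed. The limit is then $M$.

(b)⇒(d). Let $M=\varinjlim L^{(n)}$. Suppose $L^{(n)}$ has been realized by a finite complex $D\colon Q^1\to Q^0$. Realize $L^{(n+1)}$ by a finite complex $D'$, and the connecting morphism by a chain map $(f^1,f^0)$. Replace $D'$ by $D'\oplus\mathrm{id}_{Q^0}$, and replace the chain map by
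$$j^1=(f^1,D),\qquad j^0=(f^0,\mathrm{id}).$$
Each $j^0_x$ is split injective. By purity and (3.2), $f^1_x\bmod p$ is injective on $\ker(D_x\bmod p)$. So $j^1_x$ is injective modulo every prime, and hence split injective.

Choose complements to the images of the diagonal blocks. By (T), each $j^i$ is the inclusion of a filtered direct summand with a free complement. Continuing inductively, the limit of these finite complexes is a complex of free filtered groups, and its web is $M$. ∎

**Proposition 3.3.** *If $P$ is not well-founded, then some admissible web over $P$ fails (d).*

*Proof.* Let $x_0>x_1>\cdots$. Put $M_1=0$. Let $M_0$ be $\mathbb Z/2$ on $\bigcup_n{\uparrow}x_n$ and $0$ elsewhere, with identity maps between the nonzero groups.

This functor is the increasing union of the analogous functors supported on the sets ${\uparrow}x_n$. So $M_0(U)$ is $\mathbb Z/2$ if $U$ contains some $x_n$, and $0$ otherwise. If ${\downarrow}y$ contains $x_n$, then $\partial y$ contains $x_{n+1}$. Hence every map $M_0(\partial y)\to M_0(y)$ is bijective, and $M$ is admissible.

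Suppose $M\cong\mathrm{FK}(D)$. Then every $D_y$ is bijective. Considering a maximal label in the support of a vector shows that $D$ is injective modulo 2. Therefore $\operatorname{coker}D$ has no element of order 2. But $\operatorname{coker}D=M_0(P)=\mathbb Z/2$. ∎

## 4. From complexes to graphs

We use the convention $p_v=\sum_{s(e)=v}s_es_e^*$, and the following standard facts about a row-finite graph $E$ without sinks.

* Under Condition (K), the ideal lattice of $C^*(E)$ is the lattice of saturated hereditary sets $H$. The quotient by $I_H$ is $C^*(E\setminus H)$, and $I_H/I_{H'}$ is Morita equivalent to the algebra of the graph restricted to $H\setminus H'$ [BPRS].
* The groups $K_0$ and $K_1$ are the cokernel and kernel of $v\mapsto\sum_{s(e)=v}r(e)-v$, with $v$ corresponding to $[p_v]$. The six-term sequences of these ideals are given by the snake lemma [CET].
* If every vertex supports two loops, then $C^*(E)$ is purely infinite [HS].

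Sign conventions for index maps do not matter, since replacing every $\delta_x$ by $-\delta_x$ gives an isomorphic web.

**Proposition 4.1.** *For every complex $D$ there is a graph $E$, all of whose vertices are regular and support two loops, such that $C^*(E)$ is tight over $P$ and $\mathrm{FK}(C^*(E))\cong\mathrm{FK}(D)$.*

*Proof.* After stabilizing, every $Q^i_x$ has infinite rank. Identify both $Q^0$ and $Q^1$ with the free filtered group on $P\times\mathbb N$. For each $x$ choose a sequence $(y_{x,n})_n$ whose set of values is ${\downarrow}x$. Define a filtered map by
$$T(x,n)=(x,n)+(x,n+1)+(x,0)+(y_{x,n},0).$$
Let $\Lambda=|D|+T$, where $|D|$ is the entrywise absolute value, and put
$$\widetilde D=\begin{pmatrix}D+\Lambda&\Lambda\\1&1\end{pmatrix}=\begin{pmatrix}1&\Lambda\\0&1\end{pmatrix}\begin{pmatrix}D&0\\0&1\end{pmatrix}\begin{pmatrix}1&0\\1&1\end{pmatrix}.$$
The factorization shows that $\mathrm{FK}(\widetilde D)\cong\mathrm{FK}(D)$. The matrix $\widetilde D$ is nonnegative, and both $D+\Lambda$ and $\Lambda$ dominate $T$ entrywise.

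Let the vertex set of $E$ be two copies of $P\times\mathbb N$. Let the number of edges from $v$ to $w$ be the coefficient of $w$ in $(1+\widetilde D)v$. Every vertex is regular and supports two loops, so Condition (K) holds and all hereditary sets are saturated.

There is a path from $v$ to $w$ exactly when the label of $w$ is at most that of $v$. So hereditary sets correspond to down-sets of $P$. The facts above now give the result. ∎

## 5. Presentations of C\*-algebras

In Sections 5 and 6, $A$ is stable, satisfies (C1), and is tight over $P$. Let $X=\operatorname{Prim}A$. It is sober and second countable, and we identify its open sets with the down-sets of $P$. The letter $Y$ denotes a difference of two down-sets.

We use three results on the E-theory of separable C\*-algebras over $X$.

**(E1)** The category $E(X)$ is triangulated, mapping cone triangles are exact, and countable $c_0$-sums are coproducts. The functors $B\mapsto K_*(B(Y))$ descend to it [DM].

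**(E2)** An element of $E(X;B,B')$ is invertible if and only if its image in $E(B(U),B'(U))$ is invertible for every $U$ [DM].

**(E3)** If $B,B'$ are separable, nuclear, stable, $\mathcal O_\infty$-stable and tight over $X$, then every invertible element of $E(X;B,B')$ is the class of an $X$-equivariant isomorphism. This combines Gabe's theorem that $KK(X)$ and $E(X)$ agree on such algebras [G1] with Kirchberg's classification theorem [G2].

Our algebra $A$ is $\mathcal O_\infty$-stable by [KR2, Corollary 9.4].

For a free filtered group $Q$ with a chosen basis, let $\widehat Q$ be $c_0$ of the basis. Let $\widehat Q(U)$ be the ideal supported on the basis elements with label in $U$. Then $K_0(\widehat Q(Y))=Q(Y)$ and $K_1(\widehat Q(Y))=0$. Writing $x_b$ for the label of a basis element $b$, we have
$$E(X;\widehat Q,B)\cong\prod_bK_0(B({\downarrow}x_b)).\tag{5.1}$$
Indeed, by (E1) it suffices to treat one basis element, with label $x$. In that case an asymptotic morphism, or a homotopy of such, is approximately equivariant exactly when it is equivalent to one with values in the ideal belonging to ${\downarrow}x$. So the left side is $E(\mathbb C,B({\downarrow}x))$. Resolving by such algebras follows the approach of [BM].

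A **cover** of $A$ is an equivariant \*-homomorphism $\varphi\colon\widehat Q^0\to A$ such that every map $Q^0({\downarrow}x)\to K_0(A({\downarrow}x))$ is onto. Covers exist. By real rank zero, each $K_0(A({\downarrow}x))$ is generated by countably many projections, and by stability all these projections can be made orthogonal.

Let $C=\{(q,f)\in\widehat Q^0\oplus C_0((0,1],A):f(1)=\varphi(q)\}$ be the mapping cone, and put $N(Y)=K_0(C(Y))$. By (1.1) and real rank zero, $Q^0(Y)\to K_0(A(Y))$ is onto for every $Y$. The extension $0\to SA\to C\to\widehat Q^0\to0$ therefore gives $K_1(C(Y))=0$ and natural exact sequences
$$0\to K_1(A(Y))\to N(Y)\to Q^0(Y)\to K_0(A(Y))\to0.\tag{5.2}$$

Since all $K_1(C(Y))$ vanish, the $N(U)$ are subgroups of $N=N(P)$, and $N(V\setminus U)=N(V)/N(U)$. Mayer–Vietoris and continuity give $N(U)=\sum_{x\in U}N({\downarrow}x)$. So $N$ is a filtered group.

Call $\varphi$ a **presentation** if $N$ is a free filtered group. We then put $Q^1=N$ and let $D\colon Q^1\to Q^0$ be the map in (5.2).

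Extending a cover by zero to $\widehat Q^0\oplus\widehat R$ replaces $N$ by $N\oplus R$. For a presentation, it replaces $D$ by $D\oplus\mathrm{id}_R$.

**Lemma 5.1.** *For a presentation, the maps in (5.2) identify $\mathrm{FK}(A)$ with $\mathrm{FK}(D)$, up to a universal sign on the $K_1$-groups.*

*Proof.* Only the index map needs checking. Let
$$Z'=\{f\in C_0((0,1],A({\downarrow}x)):f(1)\in A(\partial x)\}.$$
The surjection $Z'\to SA(\{x\})$ has contractible kernel, so $K_0(Z')\cong K_1(A(\{x\}))$. Under this isomorphism the index map is, up to a universal sign, induced by evaluation at 1.

Let $z\in K_1(A(\{x\}))\subseteq N(\{x\})$, and lift it to $t\in N({\downarrow}x)$. Let $Z$ be the kernel of $C({\downarrow}x)\to\widehat Q^0(\{x\})$. The class $t$ vanishes in $Q^0_x$, so it comes from some $w\in K_0(Z)$.

Under $Z\to Z'$, $(q,f)\mapsto f$, the class $w$ goes to the class corresponding to $z$. Under $Z\to\widehat Q^0(\partial x)$ it goes to $Dt$. Since $f(1)=\varphi(q)$, the index of $z$ is $\pm\varphi_*(Dt)$. ∎

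**Proposition 5.2.** *Let $A$ and $A'$ be stable, satisfy (C1), be tight over $P$, and have presentations. Then every isomorphism $\psi\colon\mathrm{FK}(A)\to\mathrm{FK}(A')$ is induced by an equivariant isomorphism $A\to A'$.*

*Proof.* By Lemma 5.1 and Proposition 2.2, after enlarging the presentations, $\psi$ is induced by a chain isomorphism $(f^1,f^0)\colon D\to D'$. By (5.1), the $f^i$ define invertible classes $\hat f^i$ in $E(X)$.

Also by (5.1), the identity $Q^1=N$ defines a class $\kappa\in E(X;\widehat Q^1,C)$. It induces an isomorphism on K-theory for every $U$. Both $\widehat Q^1(U)$ and $C(U)$ are nuclear and satisfy the UCT, the latter as an extension of $\widehat Q^0(U)$ by $SA(U)$. So $\kappa$ is invertible by (E2). The same holds for the analogous class $\kappa'$.

Put $\beta=\kappa'\hat f^1\kappa^{-1}$ and consider the mapping cone triangles
$$\begin{array}{ccccccc}SA&\to&C&\to&\widehat Q^0&\to&A\\ &&\downarrow{\scriptstyle\beta}&&\downarrow{\scriptstyle\hat f^0}&&\\ SA'&\to&C'&\to&\widehat Q'^0&\to&A'.\end{array}$$
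The square commutes: after precomposing with $\kappa$, this follows from (5.1) and $D'f^1=f^0D$. Complete it to an isomorphism of triangles by some $\alpha\in E(X;A,A')$.

On $K_0(A({\downarrow}x))$, which is a quotient of $Q^0({\downarrow}x)$, the class $\alpha$ acts as $f^0$. On $K_1(A(\{x\}))\subseteq N(\{x\})$ it acts as $f^1_x$. So $\alpha$ induces $\psi$, and (E3) finishes the proof. ∎

## 6. Existence of presentations

The next lemma is where coefficients enter. Its last step is the classical argument that countably generated locally projective modules are projective (cf. [Z]), followed by Eilenberg's swindle.

**Lemma 6.1.** *Let $N$ be a filtered group such that, for all down-sets $U$ and primes $p$,*

(α) *$N/N(U)$ is a free abelian group;*

(β) *$N(U)+pN=\bigcap_{y\notin U}\big(N(W_y)+pN\big)$.*

*Then $N\oplus R$ is a free filtered group for some free filtered group $R$.*

*Proof.* Let $y\in P$, let $u\in N({\downarrow}y)$, and let $\lambda\in\operatorname{Hom}(N,\mathbb Z)$ vanish on $N(W_y)$. Write $\lambda\otimes u$ for the map $g\mapsto\lambda(g)u$. It is filtered, because every down-set either contains $y$ or is contained in $W_y$.

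Let $\mathcal F$ be the set of finite sums of such maps. If $r$ is filtered, then $(\lambda\otimes u)r=(\lambda r)\otimes u$ has the same form. In particular, $1-\mathcal F$ is closed under composition.

*Step 1. For $g\in N$ and $n\ge1$ there is $e\in\mathcal F$ with $(1-e)g\in nN$.*

By composing, it suffices to treat a prime $n=p$. The set $U_p=\{y:g\notin N(W_y)+pN\}$ is a down-set. By (β),
$$g\equiv u_1+\dots+u_k\pmod{pN}\qquad\text{with }u_i\in N({\downarrow}y_i),\ y_i\in U_p.$$
By (α) there are functionals $\lambda_i$ vanishing on $N(W_{y_i})$ with $\lambda_i(g)\equiv1\pmod p$. Take $e=\sum\lambda_i\otimes u_i$.

*Step 2. For $g\in N$ there is $e\in\mathcal F$ with $eg=g$.*

The down-set $U=\{y:g\notin N(W_y)\}$ contains every $U_p$. So the image of $g$ in the free group $N/N(U)$ is divisible by every prime, and hence $g\in N(U)$. Thus $g\in N(V)$, where $V={\downarrow}y_1\cup\dots\cup{\downarrow}y_k$ for some $y_i\in U$.

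By (α) there are functionals $\lambda_i$ vanishing on $N(W_{y_i})$ with $\lambda_i(g)\neq0$. After scaling, they take a common value $n\geq 1$ at $g$.

By Step 1, $(1-e')g=nh$ for some $e'\in\mathcal F$ and $h\in N$. Since $nh\in N(V)$ and $N/N(V)$ is torsion-free, we can write $h=\sum u_i$ with $u_i\in N({\downarrow}y_i)$. Take $e=e'+\sum\lambda_i\otimes u_i$.

*Step 3.* Enumerate $N=\{g_1,g_2,\dots\}$. Put $r_0=1$ and $r_k=(1-e_k)r_{k-1}$, where $e_k\in\mathcal F$ fixes $r_{k-1}g_k$. Then $r_k$ kills $g_1,\dots,g_k$, so $\mathrm{id}=\sum_ke_kr_{k-1}$ pointwise.

Expanding each term gives $\mathrm{id}=\sum_j\lambda_j\otimes u_j$, with associated points $y_j$. The functionals coming from $e_kr_{k-1}$ kill $g_1,\dots,g_{k-1}$. So for each $g$, only finitely many $\lambda_j(g)$ are nonzero.

Let $Q$ be free on elements $b_j$ with labels $y_j$. The filtered maps $g\mapsto\sum\lambda_j(g)b_j$ and $b_j\mapsto u_j$ exhibit $N$ as a filtered direct summand of $Q$. For $R=Q^{(\mathbb N)}$ we then have $N\oplus R\cong R$. ∎

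**Proposition 6.2.** *The algebra $A$ has a presentation in each of the following cases.*

1. *$A$ satisfies (C3) and (C4).*
2. *$P$ is well-founded and every $K_1(A(\{x\}))$ is free.*

*Proof.* Take any cover, with filtered group $N$.

(1) It suffices to check (α) and (β), since we can then extend the cover by zero on $\widehat R$.

By (5.2), $N/N(U)$ is an extension of a subgroup of $Q^0(P\setminus U)$ by $K_1(A/A(U))$. Both groups are free, so (α) holds.

By the Künneth formula, $K_0(C(Y);\mathbb Z/p)=N(Y)/p$ and $K_1(\widehat Q^0(Y);\mathbb Z/p)=0$. So we have natural exact sequences
$$0\to K_1(A(Y);\mathbb Z/p)\to N(Y)/p\to Q^0(Y)/p.$$
Suppose that $g\in N(P\setminus U)/p$ vanishes in $N({\uparrow}y)/p$ for every $y\notin U$. Then its image in $Q^0(P\setminus U)/p$ is zero, so $g\in K_1(A/A(U);\mathbb Z/p)$. This class vanishes in $K_1(A/A(W_y);\mathbb Z/p)$ for every $y\notin U$. Since $U=\bigcap_{y\notin U}W_y$, condition (C4) gives $g=0$. This proves (β).

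(2) By (5.2), $Q_x:=N({\downarrow}x)/N(\partial x)$ is free. Choose sections $Q_x\to N({\downarrow}x)$, and let $\sigma\colon Q=\bigoplus Q_x\to N$ be their sum. Well-founded induction gives $\sigma Q({\downarrow}x)=N({\downarrow}x)$, and so $\sigma Q(U)=N(U)$ for every $U$.

Let $t\neq0$ in $Q$, and let $x$ be maximal with $t_x\ne0$. The image of $\sigma t$ in $N({\uparrow}x)$ is the image of $t_x$ under $N(\{x\})\to N({\uparrow}x)$. This map is injective, because $K_1(C({\uparrow}x\setminus\{x\}))=0$. So $\sigma$ is a filtered isomorphism. ∎

## 7. Proofs of the main results

Property (L) in the next proposition corresponds to the prime generation of regular graph monoids in [ABCPV]. We give a direct proof.

**Proposition 7.1.** *Every purely infinite graph algebra satisfies (C1)–(C4).*

*Proof.* The conditions are invariant under stable isomorphism. By desingularization [DT], we may assume that $E$ is row-finite without sinks. By [HS], $E$ satisfies Condition (K) and $C^*(E)$ has real rank zero. Its ideals and quotients are Morita equivalent to graph algebras, so they are nuclear, satisfy the UCT, and have free $K_1$. This gives (C1) and (C3).

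(C2). Saturating a hereditary set never adds a vertex lying on a cycle. Indeed, each stage of the saturation is hereditary, and a hereditary set containing all successors of such a vertex contains the vertex itself. It follows that if $v$ lies on a cycle and $p_v$ lies in a sum of ideals, then $p_v$ lies in one of them. So $p_v$ generates a local ideal.

Given an ideal $I$, let $J$ be generated by those $p_v\in I$ for which $v$ lies on a cycle. Then $I/J$ is Morita equivalent to the algebra of a graph without cycles, so it is AF. It is also purely infinite, and hence zero.

(C4). Consider the Toeplitz extension
$$0\to J_E\to\mathcal TC^*(E)\to C^*(E)\to0.$$
The ideal $J_E$ is a direct sum of algebras of compact operators, one for each vertex $v$, with minimal projections $q_v=p_v-\sum_{s(e)=v}s_es_e^*$. The algebra $\mathcal TC^*(E)$ is KK-equivalent to $c_0(E^0)$ [FR, Pi]. Hence the index map embeds $K_1(C^*(E);\mathbb Z/p)$ in $K_0(J_E;\mathbb Z/p)=\bigoplus_{E^0}\mathbb Z/p$.

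For saturated hereditary $H$, the graph $E\setminus H$ is again row-finite without sinks. The map $\mathcal TC^*(E)\to\mathcal TC^*(E\setminus H)$ sends $q_v$ to $q_v$ for $v\notin H$, and to $0$ for $v\in H$. So we have embeddings
$$K_1(C^*(E)/I_H;\mathbb Z/p)\subseteq\bigoplus_{E^0\setminus H}\mathbb Z/p,$$
under which quotient maps become restrictions of coordinates. Since $\bigcap I_{H_\alpha}=I_{\bigcap H_\alpha}$, (C4) follows. ∎

By Propositions 7.1 and 6.2, the stabilization of every purely infinite graph algebra has a presentation.

**Proof of Theorem A.** Lemma 5.1 gives (a)⇒(d). Proposition 4.1 gives (d)⇒(a), with $E$ of the stated form. Proposition 3.2 gives the equivalence with (b) and (c). Statement (i) follows from Lemma 3.1(1) and Proposition 3.3.

Statement (ii) follows from Lemma 3.1(3). For its last sentence, note that any functor $M_0$ extends to an admissible web: map a free group onto each $\ker(M_0(\partial x)\to M_0(x))$. ∎

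**Proof of Theorem B.** Use the given order isomorphism to regard both algebras as tight over $P_A$. Apply Proposition 5.2 to their stabilizations. ∎

**Proof of Theorem C.** Necessity follows from Proposition 7.1, together with the freeness of $K_1$ for subquotients of these graph algebras.

Conversely, under either set of hypotheses, $A\otimes\mathbb K$ has a presentation by Proposition 6.2. By Lemma 5.1 and Proposition 4.1, there is a purely infinite graph algebra $C^*(E)$, tight over $P_A$, with $\mathrm{FK}(C^*(E))\cong\mathrm{FK}(A)$. Proposition 5.2 gives $A\otimes\mathbb K\cong C^*(E)\otimes\mathbb K$. ∎

**Proof of Corollary D.** The extension $A$ is separable, nuclear and purely infinite [KR1]. Every ideal of $A$ is an extension of an ideal of $B$ by an ideal of $I$, so it satisfies the UCT. Moreover, $A$ has real rank zero exactly when the exponential map vanishes [BP]. So the stated conditions are equivalent to (C1) and (C2). By Theorem C, it remains to derive (C3) and (C4) from them.

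For an ideal $J$ of $A$, real rank zero gives an exact sequence
$$0\to K_1(I/(I\cap J))\to K_1(A/J)\to K_1(A/(I+J)).\tag{7.1}$$
The outer groups are free, so (C3) holds.

Since $K_1(A/(I+J))$ is torsion-free, $K_0(A/(I+J);\mathbb Z/p)=K_0(A/(I+J))/p$. Hence $K_0(A/J;\mathbb Z/p)$ maps onto this group, and (7.1) is also exact with coefficients in $\mathbb Z/p$.

Now let $J=\bigcap J_\alpha$. The ideal lattice is a lattice of down-sets, so $\bigcap(I+J_\alpha)=I+J$. Suppose that $z\in K_1(A/J;\mathbb Z/p)$ vanishes in every $K_1(A/J_\alpha;\mathbb Z/p)$. By (C4) for $B$, its image in the last term of (7.1) is zero. So $z$ comes from some $z'\in K_1(I/(I\cap J);\mathbb Z/p)$. By (7.1) for $J_\alpha$, the class $z'$ vanishes in every $K_1(I/(I\cap J_\alpha);\mathbb Z/p)$. By (C4) for $I$, we get $z'=0$. ∎

Condition (L) cannot be dropped from Corollary D. It fails for $C(\mathbb N\cup\{\infty\})\otimes\mathcal O_2$, which is a split extension of $\mathcal O_2$ by $c_0\otimes\mathcal O_2$.

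**Example 7.2.** Let $E$ have vertices $v_0,v_1,\dots$, with two loops at each vertex and one edge $v_n\to v_{n+1}$. Let $A=C^*(E)\otimes\mathcal O_3$. Its nonzero ideals form a chain $A=A_0\supset A_1\supset\cdots$ with zero intersection.

The complex of $E$ is $v_n\mapsto v_n+v_{n+1}$. By the Künneth formula, $K_0(A_n)=\mathbb Z/2$ and $K_1(A_n)=0$, and the inclusions induce isomorphisms. So $K_*(A_m/A_n)=0$ for $m<n$.

By [PR, Theorem 4.2], a separable purely infinite algebra has real rank zero if its primitive ideal space has a basis of compact open sets and all maps $K_0(I)\to K_0(I/J)$ are onto. This applies to $A$, so $A$ satisfies (C1)–(C3).

However, $K_1(A;\mathbb Z/2)=\mathbb Z/2$, while $K_1(A/A_n;\mathbb Z/2)=0$ for all $n$. So (C4) fails. By Theorem C, $A$ is not stably isomorphic to a graph algebra, although each quotient $A/A_n$ with $n\ge1$ is.
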